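\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\LL{\mathbb{L}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\ii{\mathrm{i}}
\def\G{\Gamma}
\def\D{\Delta}
\def\K{\mathcal{K}}
\def\NN{\mathcal{N}}
\def\E{\mathcal{E}}
\def\J{\mathcal{J}}
\def\Q{\mathcal{Q}}
\def\vp{\varepsilon}
\def\ov{\overline}

\title{Noise-induced blow-up in stochastic 3D Navier--Stokes equations for arbitrary initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a linear multiplicative Gaussian noise of convolution type for which the unforced Navier--Stokes equation on $\R^3$ has no global probabilistically strong $H^1$ solution other than zero. Every nonzero initial velocity, however small, blows up in finite time with positive probability. The noise is the sum of a first order Stratonovich term, which preserves all the norms $H^s$, and of a term $\lambda X\,d\beta$ with an arbitrary $\lambda\ne0$. For $\lambda=0$ the usual energy identity holds pathwise and small data are global, but all large multiples of any nonzero datum still blow up with positive probability. In both cases there are open sets of data for which this probability is arbitrarily close to one.
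\end{abstract}

\section{Introduction}

This work concerns the stochastic $3D$ Navier--Stokes equation
\begin{equation}\label{ns}
\begin{aligned}
&dX-\D X\,dt+(X\cdot\nabla)X\,dt=\sum_{i\ge1}B_i(X)\circ d\beta_i+\lambda X\,d\beta_0+\nabla\pi\,dt,\\
&\nabla\cdot X=0\quad\mbox{on }(0,\infty)\times\R^3,\qquad X(0)=x.
\end{aligned}
\end{equation}
The $\beta_i$ are independent $(\mathcal F_t)$-Brownian motions, $\circ$ is the Stratonovich product and $\lambda\in\R$. The operators $B_iu=h_i*u$ are convolutions with real $3\times3$ matrix kernels of Schwartz class. They will map divergence free fields to divergence free fields and satisfy
\begin{equation}\label{hyp}
B_iB_j=B_jB_i,\qquad B_i^*=-B_i,\qquad \sum_{i\ge1}|B_iu|_2^2\le C|\nabla u|_2^2,
\end{equation}
where $|\cdot|_p$ is the norm of $L^p(\R^3)$.

Let $V$ be the space of real divergence free fields in $H^1$ and $\mathcal P$ the Leray projection. Put $N(u,v)=-\mathcal P\nabla\cdot(u\otimes v)$ and $N(u)=N(u,u)$. As in \cite{BR}, the substitution $X=\G y$, where
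$$\G(t)=\zeta(t)\G_0(t),\qquad \zeta(t)=e^{\lambda\beta_0(t)-\lambda^2t/2},\qquad \G_0(t)=\exp\sum_{i\ge1}\beta_i(t)B_i,$$
turns \eqref{ns} into the random equation
\begin{equation}\label{rnd}
y(t)=e^{t\D}x+\int_0^te^{(t-s)\D}\G^{-1}(s)N(\G(s)y(s))\,ds.
\end{equation}
The equivalence follows from It\^o's formula applied at each frequency. The operator $\G_0(t)$ is a unitary Fourier multiplier, and
\begin{equation}\label{bil0}
\|N(u,v)\|_{H^{-1/2}}\le C\|u\|_{H^1}\|v\|_{H^1}.
\end{equation}
Hence, for $x\in V$, the contraction principle gives a unique maximal solution $y\in C([0,\tau);V)$, with $\tau=\tau(x)>0$. It is adapted, it is smooth in space for $t>0$, and
\begin{equation}\label{en}
|y(t)|_2^2+2\int_0^t|\nabla y|_2^2\,ds=|x|_2^2.
\end{equation}
On $\{\tau<\infty\}$ we have $|{\rm curl}\,X(t)|_2\to\infty$ as $t\uparrow\tau$. If $\lambda=0$, then \eqref{en} holds for $X$ itself.

Barbu and R\"ockner \cite{BR} considered an It\^o noise with finitely many scalar kernels in $L^1$. They left open the existence of a global probabilistically strong mild solution. What they proved is global existence for the random equation, under a smallness condition that depends on the entire Brownian path. See \cite{RZZ} for a rough path interpretation and \cite{MR} for gradient dependent noise. A large literature shows that linear noise can \emph{prevent} singularities with high probability \cite{GV,FL,JR}. For energy conserving transport noise in the $3D$ Navier--Stokes equation this was recently proved by Agresti \cite{Ag}.

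In the deterministic theory, Tao \cite{Tao} proved blow-up for an averaged nonlinearity, and Miller \cite{Mi} for Fourier-restricted equations with weak dissipation. Blow-up with a smooth force was obtained in \cite{OA} (see also \cite{LR}), and an unforced singularity has been announced by Alp\"oge and Buckmaster (see the account in \cite{Sur}). A deterministic singularity survives a spatially constant transport noise, since such a noise only translates the solution. This applies, however, only to data which are already singular without noise.

We show that linear convolution noise can \emph{create} singularities, and that it can do so from every nonzero datum. Neither the Laplacian nor the nonlinearity is modified, and there is no force. The closest result known to us is that of de Bouard and Debussche \cite{dBD} for the supercritical Schr\"odinger equation; see also \cite{Ro} for a dyadic model with additive noise. None of the blow-up theorems quoted above is used in the proof.

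We write $\xi$ for the space variable and $k$ for the frequency. A Fourier multiplier is identified with its symbol, and $\mathcal P_k$ is the symbol of $\mathcal P$. A multiplier $m$ is called real if $m(-k)=\ov{m(k)}$. Let $\D_j$ be the indicator of $\{2^j\le|k|<2^{j+1}\}$ and put
$$\|u\|_*=\sup_{j\in\Z}2^{j/2}|\D_ju|_2.$$
Then $|u|_{3,\infty}\le C\|u\|_*\le C\|u\|_{H^1}$, where $|\cdot|_{3,\infty}$ is the weak $L^3$ norm. The H\"older and Hausdorff--Young inequalities in Lorentz spaces give
\begin{equation}\label{bil}
|1_EN(u,v)|_2\le C2^j|E|^{1/6}|u|_{3,\infty}|v|_{3,\infty},\qquad E\subset\{|k|\le2^{j+1}\}.
\end{equation}

Our main result is the following.

\begin{theorem}\label{main}
There are kernels $h_i$ satisfying \eqref{hyp} with the following properties.
\begin{itemize}
\item[\rm(i)] If $\lambda\ne0$, then $\PP(\tau(x)<\infty)>0$ for every $x\in V\setminus\{0\}$.
\item[\rm(ii)] If $\lambda=0$, then for every $x\in V\setminus\{0\}$ there is $\mu_0$ such that $\PP(\tau(\mu x)<\infty)>0$ for all $\mu\ge\mu_0$.
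\item[\rm(iii)] For all $\lambda\in\R$ and $\vp>0$ there is a nonempty open set of $x\in V$ such that $|x|_2<\vp$ and $\PP(\tau(x)<\vp)>1-\vp$.
\end{itemize}
\end{theorem}

\begin{remark}\rm
The singularities are caused by the noise. Part (i) includes small data, and part (ii) includes smooth axisymmetric data without swirl. In both cases the deterministic solution is globally smooth \cite{FK,UY}. By Theorem \ref{small} below, the probability in (i) tends to zero with $x$, and the restriction to large $\mu$ in (ii) is necessary.
\end{remark}

The proof has three parts. We design the It\^o correction of the noise so that the drift of \eqref{ns} blows up in a way that is stable in a critical norm. We make the martingale part small in that norm by giving independent phases to small sets of frequencies. This combines the scaling limit of \cite{Ga,FL} with the Wiener randomization of \cite{BOP}. Finally, following the scheme of \cite{dBD}, we steer an arbitrary datum towards the blow-up region. Random phases can focus part of a field and disperse the rest, and the nonlinearity supplies the missing frequencies, as in \cite{AS}.

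\section{Proof of Theorem \ref{main}}

The deterministic ingredient is proved in Section 3.

\begin{proposition}\label{det}
There exist a power of two $\rho>1$, a rotation $R$, a Hermitian matrix $A(k)$ smooth in $k\ne0$, a field $u_*\in V$ and constants $\eta,T_*,C_*>0$ such that:
\begin{itemize}
\item[\rm(a)] $A$ is a real multiplier, $A(k)$ preserves $k^\perp$, $2|k|^2\le A(k)\le C_*|k|^2$, and $A(\rho Rk)=\rho^2RA(k)R^{-1}$.
\item[\rm(b)] $\hat u_*$ is supported in a finite union $D=-D$ of disjoint closed balls, with $0\notin D$. For each ball there is $e\in\C^3$ such that, on this ball, $\mathcal P_ke$ spans the lowest eigenspace of $A(k)$, the two other eigenvalues coincide, and $\hat u_*(k)\in\C\,\mathcal P_ke$.
\item[\rm(c)] Let $v,Z\in C([0,T];V)$ and $\zeta\in C([0,T])$ satisfy, in the mild sense,
\begin{equation}\label{mf}
\partial_tv+Av=\zeta N(v+Z).
\end{equation}
If $\|v(0)-u_*\|_*\le\eta$, and $|Z|_3\le\eta$, $|\zeta-1|\le\eta$ on $[0,T]$, then $T<T_*$ and $\|v\|_*\le C_*$ on $[0,T]$.
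\end{itemize}
\end{proposition}

By scaling, (c) remains true if $u_*$ and $T_*$ are replaced by
$$u^n(\xi)=\rho^nR^nu_*(\rho^nR^{-n}\xi),\qquad T_n=\rho^{-2n}T_*,\qquad n\in\Z.$$

We now define the noise. Let $\varpi(k)=|k|^4/(1+|k|^4)$, and let $\vp_0>0$ be a constant, fixed in Lemma \ref{prob}. By partitions of unity, there are real valued odd functions $\varphi_i\in C_0^\infty(\R^3\setminus\{0\})$ such that
\begin{equation}\label{fine}
|{\rm supp}\,\varphi_i|^{1/6}\le\vp_0\varpi\quad\mbox{on supp}\,\varphi_i,
\end{equation}
and whose span is dense, for locally uniform convergence, in the odd continuous functions on $\R^3\setminus\{0\}$. We normalize them so that $\|\varphi_i\|_{C^i}\le2^{-i}$, and put
$$\psi_i=\varphi_i\Big(\sum_l\varphi_l^2\Big)^{-1/2},\quad \Sigma=(2A-3|k|^2)^{1/2},\quad \hat h_{2i-1}=\ii\psi_i\Sigma,\quad \hat h_{2i}=\ii\psi_i|k|I.$$
Since $\sum\psi_i^2=1$, condition \eqref{hyp} holds and
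\begin{equation}\label{ito}
\D+\frac12\sum_iB_i^2=-A.
\end{equation}
By \eqref{fine} and the Hausdorff--Young and H\"older inequalities,
\begin{equation}\label{gain}
\sum_i|\varpi^{-1}B_ig|_3^2\le C\vp_0^2|\nabla g|_2^2.
\end{equation}

A \emph{path} is a family of multipliers $\G(t)=\zeta(t)\exp(\ii\Phi_1\Sigma+\ii\Phi_2|k|)$. Here the $\Phi_j(t,k)$ are real valued, continuous for $k\ne0$, odd in $k$ and zero at $t=0$. The function $\zeta$ is positive and continuous, $\zeta(0)=1$, and $\zeta\equiv1$ if $\lambda=0$. Paths converge if $(\zeta,\Phi_1,\Phi_2)$ converge locally uniformly. The process $\G$ of Section 1 is almost surely a path. Its law has full support, because the span of the $\psi_i$ is dense and the support of a centered Gaussian measure is the closure of its Cameron--Martin space. Equation \eqref{rnd} makes sense for every path.

We write $x_m\rightsquigarrow x$ if $(x_m)$ is bounded in $V$ and $|x_m-x|_3\to0$.

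\begin{lemma}\label{cont}
Let $\G_m\to\G$ be paths, $x_m\rightsquigarrow x$ and $T<\infty$. Put $j_m(t)=e^{t\D}(x_m-x)$. Then $\sup_{t\le T}|\G_m(t)j_m(t)|_3\to0$. If the solution $y$ for $(x,\G)$ exists on $[0,T]$, then so does the solution $y_m$ for $(x_m,\G_m)$ when $m$ is large, and $y_m-y-j_m\to0$ in $C([0,T];V)$.
\end{lemma}

\begin{proof}
Since $\dot H^{1/2}\subset L^3$, a multiplier $g$ maps $H^1$ to $L^3$ with norm at most $C\sup|g(k)|\min(|k|^{1/2},|k|^{-1/2})$. In this weighted norm $\G_m(t)e^{t\D}\to\G(t)e^{t\D}$ uniformly in $t\le T$, and the limits form a compact subset of the closure of $C_0^\infty(\R^3\setminus\{0\})$. Multipliers in $C_0^\infty$ are bounded on $L^3$, so the first claim follows. By interpolation it also holds in $L^4$.

Hence $\G_m^{-1}N(\G_m(y+j_m))-\G^{-1}N(\G y)$ tends to zero in $H^{-1}$, uniformly on $[0,T]$. By \eqref{bil0} it is bounded in $H^{-1/2}$, so it tends to zero in $H^{-3/4}$. Therefore $d_m=\|y_m-y-j_m\|_{H^1}$ satisfies
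$$d_m(t)\le o(1)+C\int_0^t(t-s)^{-3/4}(d_m+d_m^2)(s)\,ds$$
as long as $y_m$ exists. The singular Gronwall lemma and a continuity argument finish the proof.
\end{proof}

\begin{lemma}\label{prob}
One can fix $\vp_0$, independently of $\lambda$, so that the following holds. There are numbers $\pi_n>0$, $n\in\Z$, with $\pi_n\to1$ as $n\to+\infty$, such that $\|u-u^n\|_*\le\eta$ and $x_m\rightsquigarrow u$ imply
$$\liminf_{m\to\infty}\PP(\tau(x_m)\le T_n)\ge\pi_n.$$
\end{lemma}

\begin{proof}
In this proof $C$ depends only on the objects in Proposition \ref{det}. We add the whole path $\beta_0$ to $\mathcal F_0$. Let $X=\G y$ start from $x\in V$, and put
$$Z^1=\G_0(t)e^{t\D}(x-u),\qquad X'=X/\zeta-Z^1.$$
By \eqref{rnd},
\begin{equation}\label{xp}
\G_0^{-1}(t)X'(t)=e^{t\D}u+\int_0^te^{(t-s)\D}\G_0^{-1}\zeta N(X/\zeta)\,ds.
\end{equation}
It\^o's formula and \eqref{ito} give $X'=v+Z^0$ on $[0,\tau)$, where
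$$v=e^{-tA}u+\int_0^te^{-(t-s)A}\zeta N(X/\zeta)\,ds,\qquad Z^0=\sum_{i\ge1}\int_0^te^{-(t-s)A}B_iX'\,d\beta_i.$$
Thus $v\in C([0,\tau);V)$ solves \eqref{mf} with $Z=Z^0+Z^1$.

Let $\sigma$ be the first time at which $|Z^0|_3\ge\eta/2$, $|Z^1|_3\ge\eta/2$ or $|\zeta-1|\ge\eta$, with $\sigma=\tau$ if there is none. By Proposition \ref{det}(c), $\sigma\le T_n$ and $|X/\zeta|_{3,\infty}\le C$ on $[0,\sigma)$. Since $\G_0$ is unitary, \eqref{xp} and \eqref{bil} yield the pathwise bound
\begin{equation}\label{bes}
|\D_jX'(t)|_2^2\le C2^{-j},\qquad t<\sigma,\ j\in\Z.
\end{equation}

For integers $l\ge0$ and $t\in[l,l+1]$, set
$$Z_l(t)=\sum_{i\ge1}\int_l^t1_{\{s<\sigma\}}\varpi^{-1}B_ie^{-(t-s)A}X'(s)\,d\beta_i(s).$$
We use the Burkholder inequality in $L^3$ (see \cite{Br}),
$$\EE\Big|\sum_i\int g_i\,d\beta_i\Big|_3^8\le C\,\EE\Big(\int\sum_i|g_i|_3^2\,ds\Big)^4.$$
For the increment $Z_l(t)-Z_l(t')$, by \eqref{gain}, \eqref{bes} and the bounds on $A$, the time integral on the right is at most
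$$C\vp_0^2\sum_j\min(1,4^j|t-t'|)\,2^{-j}\le C\vp_0^2|t-t'|^{1/2}.$$
Kolmogorov's criterion then gives
\begin{equation}\label{kol}
\EE\Big[\sup_{l\le t\le l+h}|Z_l(t)|_3^8\,\Big|\,\mathcal F_l\Big]\le C\vp_0^8h^2,\qquad 0<h\le1.
\end{equation}

By Proposition \ref{det}(a) and Mikhlin's theorem, $\varpi e^{-tA}$ has norm at most $C(1+t)^{-2}$ on $L^3$. For $t\in[l,l+1]$ with $t\le\sigma$ and $t<\tau$,
$$Z^0(t)=\varpi Z_l(t)+\sum_{l'<l}\varpi e^{-(t-l'-1)A}Z_{l'}(l'+1).$$
So there is $c>0$, independent of $\vp_0$ and $n$, such that $|Z^0|_3\le\eta/4$ up to time $\sigma$ whenever all the $|Z_l|_3$ stay below $c$ up to time $T_n$. We fix $\vp_0$ so that, by \eqref{kol}, the conditional probability that $|Z_l|_3$ reaches $c$ on $[l,l+h]$ is at most $h^2/2$. Successive conditioning gives
$$\PP(\tau=\sigma\le T_n)\ge\pi_n-\PP\Big(\sup_{t\le T_n}|Z^1|_3\ge\eta/2\Big),$$
where
$$\pi_n=\Big(1-\frac12\min(T_n,1)^2\Big)^{\lceil T_n\rceil}\,\PP\Big(\sup_{t\le T_n}|\zeta-1|<\eta\Big).$$
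For $x=x_m$, the term involving $Z^1$ tends to zero by Lemma \ref{cont}.
\end{proof}

Take $x_m=u$ and $n$ large. Since $|u^n|_2=\rho^{-n/2}|u_*|_2$, this proves Theorem \ref{main}(iii).

For (i) and (ii), let $\NN$ be the set of $x\in V$ with $\tau(x)=\infty$ almost surely. Let $\NN_r$ be the $L^3$ closure of $\{x\in\NN:\|x\|_{H^1}\le r\}$, and let $\K$ be the $H^1$ closure of $\bigcup_r\NN_r$. Lemma \ref{prob} shows that
\begin{equation}\label{avoid}
\|u-u^n\|_*\ge\eta\qquad\mbox{for all }u\in\K,\ n\in\Z.
\end{equation}
We denote by $\J_l$ the Bessel functions of the first kind.

\begin{lemma}\label{inv}
The set $\K$ is invariant under:
\begin{itemize}
\item[\rm(a)] the map $x\mapsto\G(t)y(t)$, for every path $\G$, as long as $y$ exists;
\item[\rm(b)] $\J_0(\varphi\Sigma/|k|)$, for every bounded odd measurable $\varphi:\R^3\to\R$;
\item[\rm(c)] every real scalar multiplier $m$ with $|m|\le1$;
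\item[\rm(d)] multiplication by positive constants, if $\lambda\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
All these maps are continuous in $H^1$, so it suffices to consider $x\in\NN_r$. Choose $x_m\in\NN$ with $\|x_m\|_{H^1}\le r$ and $x_m\rightsquigarrow x$. By uniqueness and independence of increments, the solution started at $x_m$ belongs to $\NN$ at time $t$ for almost every path. Since the law has full support, we can choose such paths $\G_m$ converging to $\G$. By Lemma \ref{cont},
\begin{equation}\label{rr}
\G(t)y(t)\in\NN_{r'}\qquad\mbox{for }r'>\zeta(t)\big(\|y(t)\|_{H^1}+2r\big).
\end{equation}
This proves (a).

Let $\Psi=\varphi\Sigma/|k|$ or $\Psi=\varphi I$, and assume first that $\varphi$ is continuous for $k\ne0$. Apply \eqref{rr} to the path $\G(s)=e^{\ii s\Psi/t}$ and let $t\to0$. The local estimates for \eqref{rnd} do not depend on $\G_0$, so $y(t)\to x$ in $H^1$. Hence $e^{\ii\Psi}x\in\NN_{4r}$. By dominated convergence, this extends to measurable $\varphi$. The path $\G(s)=\mu^{s/t}$ gives (d) in the same way.

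Now replace $\varphi$ by $\varphi\sin(\vartheta|k|^2)$, $\vartheta>0$. By the Jacobi--Anger formula,
$$\sum_{l\in\Z}e^{-\ii l\vartheta\D}\J_l(\Psi)x\in\NN_{4r},$$
and the series converges absolutely in $H^1$. The free Schr\"odinger evolution of an $H^1$ function tends to zero in $L^3$. Letting $\vartheta\to\infty$, we obtain $\J_0(\Psi)x\in\NN_{4r}$, which proves (b). Finally, $\J_0$ is even and takes every value in $[0,1]$. So each $m$ in (c) equals $e^{\ii\varphi_1}\J_0(\varphi_2)$ almost everywhere, with bounded odd $\varphi_1,\varphi_2$.
\end{proof}

\begin{lemma}\label{cone}
The cone $\K_\infty=\{u:\mu u\in\K\mbox{ for all }\mu>0\}$ contains only $0$.
\end{lemma}

\begin{proof}
The cone is invariant under all bounded real scalar multipliers, and under the multipliers of Lemma \ref{inv}(b). Suppose that it contains $u\ne0$. We may assume that $\hat u$ is supported in two very small balls centered at points $\pm k_0\ne0$. Since $\nabla\cdot u=0$, the component of $u$ along $k_0$ is then small compared with $u$ in $L^2$. Thus
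$$\mathcal M=\int_{\R^3}u\otimes u\,d\xi$$
is not a multiple of the identity.

Consider the path $\G\equiv I$. The solution with datum $\mu u$ is $\mu U(\mu t)$, where $U$ solves the deterministic Navier--Stokes equation with viscosity $1/\mu$ and datum $u$. By \cite{Ka}, $U$ is bounded in $H^7$ on a fixed time interval, uniformly in $\mu\ge1$. By Taylor's formula, for each $c>0$,
$$\mu U(c/\mu)=\mu u+cN(u)+O(1/\mu)\quad\mbox{in }H^1.$$
This field belongs to $\K$ by Lemma \ref{inv}(a). Apply the multiplier $1_{\{|k|\le|k_0|/2\}}$, which annihilates $u$, and let $\mu\to\infty$. We find that $w=1_{\{|k|\le|k_0|/2\}}N(u)$ belongs to $\K_\infty$. Since $u\otimes u\in L^1$,
$$\hat w(k)=-\ii\mathcal P_k\mathcal Mk+o(|k|)\qquad\mbox{as }k\to0.$$

Let $n\to-\infty$ along a sequence on which $R^n\to I$. On each ball of Proposition \ref{det}(b), uniformly in $k$,
$$\rho^{-n}\hat w(\rho^nR^nk)\cdot\ov{R^n\mathcal P_ke}\ \longrightarrow\ -\ii\,\mathcal Mk\cdot\mathcal P_k\ov e.$$
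The limit is nonzero almost everywhere. Otherwise $|k|^2(\mathcal Mk\cdot\ov e)=(\mathcal Mk\cdot k)(k\cdot\ov e)$ as polynomials. The irreducible polynomial $|k|^2$ would then divide $\mathcal Mk\cdot k$, and $\mathcal M$ would be scalar.

Choose a compact set $D'=-D'\subset D$ on which the limit does not vanish and $\hat u_*$ is bounded, with $\|1_{D'}u_*-u_*\|_*<\eta$. For a suitable $n$, the component of $\hat w$ in the lowest eigenspace of $A$ is bounded away from zero on $D''=\rho^nR^nD'$. On $D''$ choose an odd $\varphi$ such that the larger eigenvalue of $|\varphi|\Sigma/|k|$ is the first zero of $\J_0$. Then $\J_0(\varphi\Sigma/|k|)$ is, on $D''$, a continuous positive multiple of the projection onto the lowest eigenspace. We apply it to $w$, and then apply a suitable bounded real scalar multiplier. This gives $1_{D''}u^n\in\K_\infty$, which contradicts \eqref{avoid}.
\end{proof}

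If (i) failed for some $x\ne0$, then $x\in\K_\infty$ by Lemma \ref{inv}(d). If (ii) failed, then $\mu x\in\K$ for arbitrarily large $\mu$, and $x\in\K_\infty$ by Lemma \ref{inv}(c). Lemma \ref{cone} excludes both cases, and Theorem \ref{main} is proved. \hfill$\square$

\section{Proof of Proposition \ref{det}}

We follow the idea of \cite{Tao} and build a configuration which reproduces itself on a smaller scale. As in \cite{Mi}, the true nonlinearity acts on selected frequencies and polarizations; here $A$ strongly damps all the others. Generation $n$ consists of two trigger waves $a_n,b_n$, a large reservoir wave $P_n$, and a finite network of fast waves. When $|b_n|$ exceeds $1$, the network starts generation $n+1$ at the maximum point of $|b_n|$.

We first study a reduced system for $a_n,b_n,P_n$, and then realize it inside \eqref{mf}. The parameters are fixed in the order $M,p,\theta,\delta,K,\eta$.

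\medskip\noindent{\bf The reduced system.} Let $M$ be a large power of two and $\rho=2M$. For complex functions of $z\in\R^3$, let $\Pi_r$ be the Fourier projection onto the ball of radius $r$. Let $\phi$ be the kernel of $\Pi_1$, normalized by $\phi(0)=1$. It is real and $O(|z|^{-2})$, it satisfies $|\phi|<1$ away from $0$, and $\nabla^2\phi(0)<0$. Put
$$\phi_{n,z_0}(z)=\phi(\rho^n(z-z_0)),\qquad\|g\|_n=\rho^{3n/2}|g|_2/|\phi|_2,\qquad\partial_n=\rho^{-2n}\partial_t.$$
A family $(a_n,b_n,P_n)_{n\in\Z}$ is \emph{admissible} if $a_n,b_n$ lie in the range of $\Pi_{2\rho^n}$, $P_n$ lies in that of $\Pi_{3\rho^n}$, and the three norms $\|\cdot\|_n$ are at most $4$. For functions in these ranges, Bernstein's inequality gives $|\nabla^jg|_\infty\le C_j\rho^{nj}\|g\|_n$. We write $F_n=|b_n|^2$, $b_n^+=b_n$ and $b_n^-=\ov b_n$.

We call $b_n$ \emph{peaked} if $\|b_n-\omega\phi_{n,z_0}\|_n\le\eta_0$ for some $z_0$ and $|\omega|=1$, where $\eta_0$ is a small absolute constant. Then $\{F_n\ge1\}$ lies in a ball about $z_0$ of radius comparable to $\rho^{-n}$, on whose double $-\nabla^2F_n\ge c\rho^{2n}$. The function $F_n$ has a unique maximum point $Y_n$, and we put
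$$H_n=\det\nabla^2F_n(Y_n)\big/\det\nabla^2(\phi_{n,0}^2)(0).$$
Both $\rho^nY_n$ and $H_n$ are Lipschitz functions of $b_n$ near $\omega\phi_{n,z_0}$, with absolute constants.

For a complex polynomial $p$, define
\begin{equation}\label{G}
G_n^\pm=\Pi_{\rho^{n+1}}\Big[a_n^{M-5}(b_n^\pm)^{2M}\,\ov{p(F_n)}\ \Pi_{\rho^n}\big(a_n^5\,p(F_n)P_{n-3}\big)\Big].
\end{equation}
Fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[1+\rho^{-3},\infty)$.

\begin{lemma}\label{sp}
For each $M$ there is a polynomial $p$, with $p(0)=0$, such that for every admissible family the following identities hold up to an error at most $\rho^{-6}$ in $\|\cdot\|_{n+1}$:
\begin{align*}
G_n^\pm&=0&&\mbox{if }F_n\le1,\\
G_n^\pm&=H_n^{-1}\big[\chi(F_n)^2a_n^M(b_n^\pm)^{2M}P_{n-3}\big](Y_n)\,\phi_{n+1,Y_n}&&\mbox{if $b_n$ is peaked}.
\end{align*}
\end{lemma}

\begin{proof}
By scaling, we take $n=0$ and drop this index. First replace $p(s)$ by $c\,\Omega^{3/2}e^{\ii\Omega s}\chi(s)$. The first identity is then exact. Let $b$ be peaked. Stationary phase \cite[Theorem 7.7.5]{Ho} gives
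$$\Omega^{3/2}\int e^{\pm\ii\Omega F}\chi(F)g\,e^{-\ii k\cdot z}dz=\frac{(2\pi)^{3/2}e^{\pm\ii(\Omega F(Y)-3\pi/4)}}{|\det\nabla^2F(Y)|^{1/2}}\,[\chi(F)g](Y)\,e^{-\ii k\cdot Y}+O(\Omega^{-1}),$$
uniformly in $b$, in $|k|\le\rho$ and in $g$ from a bounded subset of $C_b^\infty$. Hence the inner projection in \eqref{G} is a bounded multiple of $\phi_{0,Y}$, up to $O(\Omega^{-1})$ in $L^2$ and thus in $C_b^\infty$. We apply the formula again to the outer projection. The two phases cancel. For a suitable constant $c>0$ we obtain the second identity, with error $O(\Omega^{-1})$.

Fix $\Omega$ large. On admissible families, \eqref{G} depends continuously on $p\in C([0,C])$, uniformly in the family, where $C$ is a bound for $F$. The Weierstrass theorem completes the proof.
\end{proof}

With this $p$ and constants $|\omega_\pm|=1$, the reduced system is
\begin{equation}\label{red}
\begin{aligned}
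\partial_nP_n+100P_n&=101\,a_nP_{n-1}-101\rho^4\,\Pi_{3\rho^n}(\ov a_{n+1}P_{n+1})+\E,\\
\partial_{n+1}a_{n+1}+\rho^{-3}a_{n+1}&=\omega_+P_{n-3}\ov{G_n^+}+\E,\\
\partial_{n+1}b_{n+1}+\rho^{-3}b_{n+1}&=\omega_-\ov P_{n-3}G_n^-+\E.
\end{aligned}
\end{equation}
Each $\E$ is an arbitrary error of size at most $\rho^{-6}$. Here and below, errors in identities between functions are measured in the norm of the generation on the left. The initial values are assumed to be within $\rho^{-6}$ of
\begin{equation}\label{init}
a_0=b_0=(1+\rho^{-2})\phi,\qquad P_n=\phi_{n,0}\ \ (-3\le n\le0),\qquad\mbox{all others }0.
\end{equation}

\begin{lemma}\label{casc}
Let $M$ be large. Suppose that an admissible family solves \eqref{red}, \eqref{init} on $[0,T]$, and that $\sup_t\|b_n\|_n\to0$ as $n\to+\infty$. Then $T\le5\rho^{-2}$, and $\|a_n\|_n,\|b_n\|_n,\|P_n\|_n\le3$ on $[0,T]$ for all $n$.
\end{lemma}

\begin{proof}
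All implied constants in this proof are absolute. The $L^1$--$L^2$ bound for $\Pi_{3\rho^n}$ gives
\begin{equation}\label{back}
\|\rho^4\Pi_{3\rho^n}(\ov a_{n+1}P_{n+1})\|_n\le C\rho\|a_{n+1}\|_{n+1},\qquad\mbox{so}\quad\|\partial_nP_n\|_n\le C\rho.
\end{equation}
Suppose that $F_n\le1$ on $[0,t]$, for some $n\ge0$. Then Lemma \ref{sp}, the damping terms and induction on $m$ give
\begin{equation}\label{dorm}
a_m,b_m=O(\rho^{-3}),\qquad P_m=O(\rho^{-2})\qquad\mbox{on }[0,t],\mbox{ for all }m>n.
\end{equation}

Let $t_1=0$. For $n\ge1$, let $t_{n+1}$ be the first time at which $\max F_n=1$, if there is one. Put $I_n=[t_n,t_n+5\rho^{-2n}]\cap[0,T]$.

As long as $F_m\le1$ for all $m<0$, we have $\partial_ma_m,\partial_mb_m=O(\rho^{-3})$ for $m\le0$. The norms $\|b_m\|_m$, $m<0$, are equicontinuous in time and initially small. So these bounds persist on $I_1$. By \eqref{back}, each $P_m$, $m\le0$, changes by $O(\rho^{-1})$ on $I_1$.

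We claim that, whenever $t_{n+1}$ exists, $I_{n+1}\subset\dots\subset I_1$ and (1)--(5) below hold. Here $z_0=0$, $z_{n+1}=Y_n(t_{n+1})$, $Q_n=|P_n(t_{n+1},z_{n+1})|$, and $Q_m=1$ for $m<0$.
\begin{enumerate}
\item[(1)] $\|b_n(t_{n+1})-\omega\phi_{n,z_n}\|_n\le\rho^{-1/4}$ for some $|\omega|=1$.
\item[(2)] At $(t_{n+1},z_{n+1})$, both $|a_n|$ and $|b_n|$ are within $\rho^{-3/2}$ of $1$.
\item[(3)] $\|\partial_na_n\|_n,\|\partial_nb_n\|_n\le5$ on $I_{n+1}$.
\item[(4)] $\max F_n\ge1+\rho^{-3}$ if $t\in I_{n+1}$ and $s:=\rho^{2n+2}(t-t_{n+1})\ge\rho^{-1/2}$.
\item[(5)] $\frac12\le Q_n\le2$ and $0.96\le Q_n/Q_{n-1}\le1.01$.
\end{enumerate}
For $n=0$ this follows from \eqref{init} and the preceding paragraph. Assume the claim up to $n$.

\emph{The source of generation $n+1$.} By (3), $a_n$ and $b_n$ vary by $O(\rho^{-2})$ on $I_{n+1}$. Thus $b_n$ stays peaked, and $\rho^nY_n$, $H_n$, $a_n(Y_n)$, $b_n(Y_n)$ vary by $O(\rho^{-2})$. So $[a_n^M(b_n^\pm)^{2M}](Y_n)$ varies by a factor $1+O(\rho^{-1})$, and its modulus is $1+O(\rho^{-1/2})$ by (2). By (1), $H_n=1+O(\rho^{-1/4})$ and $|z_{m+1}-z_m|\le C\rho^{-m}$ for $0\le m\le n$. Together with \eqref{back}, this gives $|P_{n-3}(t_{n+1},z_{n+1})|=Q_{n-3}+O(\rho^{-1})$. Moreover, on $I_{n+1}$,
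$$|P_{n-3}(t,z)-P_{n-3}(t_{n+1},z_{n+1})|\le C\rho^{-7}+C\min(1,\rho^{n-3}|z-z_{n+1}|).$$
Let $S^\pm$ be the main terms on the right of the last two equations in \eqref{red}, with $G_n^\pm$ replaced by the expression in Lemma \ref{sp}. On $I_{n+1}$ we get
\begin{equation}\label{src}
\begin{gathered}
\partial_{n+1}a_{n+1}=S^++O(\rho^{-3}),\qquad\partial_{n+1}b_{n+1}=S^-+O(\rho^{-3}),\\
S^\pm=\omega'_\pm\nu\,\chi(\max F_n)^2\phi_{n+1,z_{n+1}}+O(\rho^{-1}),
\end{gathered}
\end{equation}
with constants $|\omega'_\pm|=1$ and $\nu=Q_{n-3}^2+O(\rho^{-1/4})$. We also have $|S^+|=|S^-|$ pointwise. For $|z-z_{n+1}|\le\rho^{-n-1}$, the number $S^\pm$ is either zero or has argument $\arg\omega'_\pm+O(\rho^{-1})$.

\emph{The triggers.} By (4) and \eqref{dorm} (or \eqref{init}, if $n=0$), integration gives
\begin{equation}\label{ramp}
(a_{n+1},b_{n+1})=(\omega'_+,\omega'_-)\,\nu s\,\phi_{n+1,z_{n+1}}+O(\rho^{-1/2})\quad\mbox{on }I_{n+1}.
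\end{equation}
Until $t_{n+2}$ we therefore have $\nu s\le1+O(\rho^{-1/2})$, and so $s\le4.1$. If $t_{n+2}$ does not exist, then $T\in I_{n+1}$. If it exists, then $\nu s=1+O(\rho^{-1/2})$ at that time, and $I_{n+2}\subset I_{n+1}$. In this case \eqref{ramp} and \eqref{src} give (1) and (3) for $n+1$, as well as $\rho^{n+1}|z_{n+2}-z_{n+1}|=O(\rho^{-1/2})$. They also give
$$\partial_{n+1}F_{n+1}(t,z_{n+2})=2\nu+O(\rho^{-1/2})\ge\tfrac13\quad\mbox{on }I_{n+2},$$
which implies (4). At $z=z_{n+2}$, the bound on the arguments shows that $|\int S^\pm ds|=(1+O(\rho^{-2}))\int|S^\pm|\,ds$. Hence $|a_{n+1}|=|b_{n+1}|+O(\rho^{-2})$ there, and (2) follows.

\emph{The reservoir.} By \eqref{back}, $P_n$ changes by $O(\rho^{-1})$ on $I_{n+1}$. Also, $\phi(z)\min(1,|z|/\rho)$ is $O(\rho^{-1/2})$ in $L^2$. Until $t_{n+2}$, the term containing $a_{n+2}$ in the equation for $P_{n+1}$ is $O(\rho^{-2})$, by \eqref{dorm} and \eqref{back}. Thus, until $t_{n+2}$,
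\begin{equation}\label{fuel}
P_{n+1}=\omega'_+P_n(t_{n+1},z_{n+1})\Big(101\nu\int_0^se^{-100(s-s')}s'\,ds'\Big)\phi_{n+1,z_{n+1}}+O(\rho^{-1/2}).
\end{equation}
At $t_{n+2}$ this yields
$$\frac{Q_{n+1}}{Q_n}=1.01\Big(1-\frac{\nu}{100}\big(1-e^{-100/\nu}\big)\Big)+O(\rho^{-1/2}).$$
Since $0.24\le\nu\le4.01$, the ratio lies in $[0.96,1.01]$. It is less than $1$ if $\nu\ge2$, and greater than $1$ if $\nu\le\frac12$. If $Q_n\ge1.9$, then $Q_{n-3}\ge1.8$, so $\nu\ge2$. If $Q_n\le0.6$, then $Q_{n-3}\le0.68$, so $\nu\le\frac12$. In all cases $Q_{n+1}\in[\frac12,2]$. The claim is proved.

Since $\sup_t\|b_n\|_n\to0$, there is a last $n$ for which $t_{n+1}$ exists. Then $T\in I_{n+1}\subset I_1$. A generation $m\ge1$ obeys \eqref{dorm} before $t_m$, obeys \eqref{ramp} and \eqref{fuel} from $t_m$ until $t_{m+1}$, and changes by $O(\rho^{-1})$ afterwards. A generation $m\le0$ stays close to \eqref{init}. So all the norms are at most $3$.
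\end{proof}

\medskip\noindent{\bf The wave vectors.} We identify $\C$ with the plane $\{k_3=0\}$. Let
$$\kappa=\frac{1+\ii\sqrt7}4,\qquad\LL=\Z+\Z\kappa,\qquad\Lambda=-M(1+2\kappa).$$
Then $|\Lambda|=\rho$. Let $R$ be the rotation about $e_3$ by the angle $\arg\Lambda$. We write $(m,j)$ for $m+j\kappa$. Since $2\kappa^2=\kappa-1$,
\begin{equation}\label{mult}
\Lambda\,(m,j)=-M\,(m-j,\,2m+2j).
\end{equation}
Let $J=\deg p$, and let $W\subset\LL$ consist of the points
\begin{gather*}
(m,0),\ \ 0\le m<M,\ m\ne3,7;\qquad (m,j),\ \ m\in\{2,3,4,6,7,8\},\ 1\le j\le J;\\
(M-1,j),\ \ |j|\le2M;\qquad w_\pm=(M,\pm2M).
\end{gather*}
Thus $W$ is a segment interrupted by two ladders and followed by a fork. We call $(3,j)$ and $(7,j)$ the \emph{rungs}. Note that $w_+=-\Lambda$ and $w_-=\Lambda\kappa$.

The \emph{nodes} of generation $n\in\Z$ are the vectors
$$f_n=\Lambda^n,\qquad k_n=f_n-f_{n-1},\qquad l_n=\kappa k_n,\qquad q_n(w)=f_{n-3}+k_nw\quad(w\in W\setminus\{0\}),$$
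and their negatives. We call $\pm k_n,\pm l_n$ triggers. We also put $q_n(0)=f_{n-3}$ and $\Q=\{q_n(w):n\in\Z,\ w\in W\}$.

\begin{lemma}\label{ar}
Let $M$ be large, independently of $J$. Then the nodes are distinct and nonzero. Up to order and a common sign, the only relations $q+q'+q''=0$ between nodes are
\begin{itemize}
\item[\rm(a)] $f_n-f_{n-1}=k_n$;
\item[\rm(b)] $q_n(w+1)-q_n(w)=k_n$ and $q_n(w+\kappa)-q_n(w)=l_n$;
\item[\rm(c)] $f_{n-3}-q_n(w_+)=k_{n+1}$ and $q_n(w_-)-f_{n-3}=l_{n+1}$.
\end{itemize}
In none of these relations are the three vectors collinear.
\end{lemma}

\begin{proof}
We use repeatedly that $\Lambda\LL\subset M\LL$. We have $q_n(w)\in\Lambda^{n-3}(1+\Lambda^2\LL)$, so $q_n(w)$ determines $n$, and hence $w$.

The triggers lie in the group $\mathbb G=(\Lambda-1)\bigcup_n\Lambda^n\LL$, and $\Q\subset1+\mathbb G$. No $m\in\{1,2,3\}$ lies in $\mathbb G$. Indeed, $m\Lambda^n\in(\Lambda-1)\LL$ with $n\ge0$ implies $m\in(\Lambda-1)\LL$, which is false for large $M$. So $\Q$, $-\Q$ and the set of triggers are disjoint. Moreover, a relation either involves three triggers, or expresses a trigger as a difference of two points of $\Q$.

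Each trigger has the form $\sigma k_j$ with $\sigma\in\{\pm1,\pm\kappa\}$. If three triggers add up to zero, the $\sigma$'s of those with the least index $j$ add up to an element of $M\LL$, hence to zero. There are then exactly two of them, and the third trigger vanishes. This is absurd.

Let $q_{n'}(w')-q_n(w)=\sigma k_j$ with $n'=n$. Then $w'-w=\sigma\Lambda^{j-n}$. For $j<n$, this number is too small to lie in $\LL$. For $j=n$ we get (b). For $j>n$, by \eqref{mult}, its first coordinate is an odd multiple of $M^{j-n}$. So $j=n+1$ and $\{w,w'\}=\{0,w_\pm\}$, which is (c).

Now let $n'>n$, and scale so that $n=3$. The difference lies in $-1+\Lambda\LL$, which forces $j=1$ and $\sigma=1$. Then $q_{n'}(w')=\Lambda+k_3w\in\Lambda+\Lambda^2\LL$, so $n'=4$ and $w=\Lambda w'$. If $w\ne0$, then $w=w_\pm$ and $w'\in\{-1,\kappa\}$. These two points are not in $W$. Hence $w=w'=0$, which is (a).

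Finally, $k_n/f_{n-1}=\Lambda-1$ is not real. Put $\gamma=\Lambda^{-2}(\Lambda-1)^{-1}$. Then $q_n(w)/k_n=w+\gamma$ and $f_{n-3}/k_{n+1}=\gamma/\Lambda$. By \eqref{mult},
$$\Lambda^{-3}=\frac{1+5\kappa}{32M^3},\qquad\Lambda^{-4}=-\frac{7+3\kappa}{128M^4}.$$
So, for large $M$, both coordinates of $\gamma$ and of $\gamma/\Lambda$ are small and nonzero. This excludes collinearity in (b) and (c).
\end{proof}

We now fix $M$ and $p$. From here on, constants may depend on them.

\medskip\noindent{\bf The amplitude equations.} Let $\mathsf h_q$ be the real horizontal unit vector obtained by rotating $q/|q|$ through a right angle. To each node we assign a unit polarization $e_q\in\C^3$, with $e_{-q}=\ov e_q$:
\begin{itemize}
\item $e_q=(\mathsf h_q+e_3)/\sqrt2$ for $q=k_n,\ l_n,\ q_n(w_\pm-1)$;
\item $e_q=\mathsf h_q$ for $q=q_n(w_\pm)$;
\item $e_q=(e_3+\varsigma_w\mathsf h_q)/(1+|\varsigma_w|^2)^{1/2}$ for $q=q_n(w)$ with $w$ a rung, where $\varsigma_w\in\C$ is chosen below;
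\item $e_q=e_3$ for all other $q\in\Q$, in particular for $q=f_n$.
\end{itemize}
For $q=q'+q''$, the interaction coefficient of the nonlinearity $N$ is
$$c(q;q',q'')=-\ii\big[(e_{q'}\cdot q)(e_{q''}\cdot\ov e_q)+(e_{q''}\cdot q)(e_{q'}\cdot\ov e_q)\big].$$
Since $q'$ and $q''$ are not collinear, direct computation gives three facts.
\begin{itemize}
\item[(F1)] If $e_{q'}=e_3$, then $c=-\ii(e_{q''}\cdot q)(e_3\cdot\ov e_q)$. This vanishes exactly when $e_{q''}$ is vertical or $e_q$ is horizontal.
\item[(F2)] If $q=q_n(w_\pm)$, $q'=q_n(w_\pm-1)$ and $q''=k_n$, then
$$|c|=\frac{|q'\times q''|\,\big||q'|^2-|q''|^2\big|}{2|q|\,|q'|\,|q''|}\ne0.$$
\item[(F3)] If $q'=q_n(w)$ with $w$ a rung, and $q''=k_n$, then $c=(c_1+c_2\varsigma_w)/(1+|\varsigma_w|^2)^{1/2}$, where $c_1,c_2$ do not depend on $\varsigma_w$ and $c_2\ne0$.
\end{itemize}

For $q$ of generation $n$, consider amplitudes $U_q=\ov U_{-q}$ in the range of $\Pi_{r_q\rho^n}$ which satisfy
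\begin{equation}\label{amp}
\partial_tU_q+\rho^{2n}d_qU_q=\Pi_{r_q\rho^n}\sum_{q'+q''=q}c(q;q',q'')U_{q'}U_{q''}+\rho^{3n}\E_q.
\end{equation}
The sum is over unordered pairs of nodes. We shall choose $r_q,d_q>0$, invariant under $q\mapsto-q$ and $q\mapsto\Lambda q$, so that \eqref{amp} reduces to \eqref{red}.

Define a level function on $W$ by
\begin{gather*}
\ell(1,0)=1,\quad\ell(2,j)=2+j,\quad\ell(3,j)=2J+3-j,\quad\ell(4,j)=2J+4-j,\\
\ell(m+4,j)=\ell(m,j)+2J+4\ \ (1\le m\le4),\qquad\ell(m,j)=4J+m+|j|\ \ (m\ge9).
\end{gather*}
Put $\ell_*=\ell(w_\pm)$ and $\ell(0,0)=-\ell_*$. The \emph{parents} of $w\ne0$ are those of its neighbors $w\pm1,w\pm\kappa$ in $W$ which have the least level. We denote that level by $\ell^-(w)$; it is always smaller than $\ell(w)$. In the first ladder, the parent of $(2,j)$ is $(2,j-1)$ and that of $(3,j)$ is $(2,j)$, for $j\ge1$. The parents of $(4,j)$ are $(3,j)$ and $(4,j+1)$, insofar as they belong to $W$. The second ladder is identical. Every other point has one parent, namely its predecessor along the segment or the fork.

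We take $r_q=2$ at the triggers, $3$ at $f_n$, $1$ at $q_n(5,0)$, $\rho$ at $q_n(w_\pm)$, and $2\ell_*+3$ elsewhere. For a small $\theta>0$, we take
$$d_{f_n}=100,\qquad d_{k_n}=d_{l_n}=\rho^{-3},\qquad d_{q_n(w)}=d_w=\theta^{\ell^-(w)-\ell(w)}/m_w.$$
Here $m_w=1+|\varsigma_w|^2$ at the rungs, $m_{w_\pm}>0$ are chosen below, and $m_w=1$ elsewhere. Introduce normalized unknowns by
\begin{gather*}
U_{f_n}=\theta^{-\ell_*}\rho^nP_n,\qquad U_{q_n(w)}=\theta^{\ell(w)}\rho^ng_{n,w}\quad(w\ne0),\\
U_{k_n}=\frac{101\,\ii\rho}{e_{k_0}\cdot f_0}\,\rho^na_n,\qquad U_{l_n}=\rho^nb_n.
\end{gather*}

Assume for the moment that $(a_n,b_n,P_n)$ is admissible, that the $\|g_{n,w}\|_n$ are bounded independently of $\theta$, and that $\|\E_q\|_n\le\theta^{\ell_*+1}$. By (F1), the relations (c) of Lemma \ref{ar} contribute nothing to the equations for $q_n(w_\pm)$. Hence, with $g_{n,0}=P_{n-3}$ and $q=q_n(w)$,
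\begin{equation}\label{net}
d_w^{-1}\partial_ng_{n,w}+g_{n,w}=m_w\Pi_{r_q\rho^n}\sum_{w'\text{ parent of }w}c_{ww'}\,t_{ww'}\,g_{n,w'}+O(\theta).
\end{equation}
Here $t_{ww'}$ is $a_n$, $b_n$ or $\ov b_n$, according as $w-w'$ is $1$, $\kappa$ or $-\kappa$. The constants $c_{ww'}$ are fixed nonzero multiples of the interaction coefficients in generation $0$. They do not depend on $n$ or $\theta$.

Let $g^*_{n,w}$ be the solution of \eqref{net} without the time derivative and the error, defined by induction on the level. In this recursion the projections act trivially, except at $(5,0)$ and $w_\pm$. The route from the origin to $(4,0)$ through the rung $(3,j)$ contributes the factor $a_n^4b_n^j\ov b_n^{\,j}$. By (F1) and (F3),
$$g^*_{n,(4,0)}=a_n^4P_{n-3}\sum_{j=1}^J\big(c'_j+c''_j\varsigma_{(3,j)}\big)F_n^j,\qquad c''_j\ne0.$$
We choose the $\varsigma_{(3,j)}$ so that the sum equals $p(F_n)$. We choose the $\varsigma_{(7,j)}$ in the same way to produce $\ov{p(F_n)}$. By (F1) and (F2),
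\begin{equation}\label{out}
g^*_{n,w_\pm}=c_\pm m_{w_\pm}G_n^\pm,\qquad c_\pm\ne0.
\end{equation}

Next consider the equations for the triggers. By (F1), the relations (a) contribute nothing, and neither does the pair $q_n(0),q_n(1,0)$. The other relations (b) contribute $O(\theta)$. In the relations (c) the powers of $\theta$ cancel. By (F1) they contribute nonzero constant multiples of $P_{n-3}\ov g_{n,w_+}$ and $\ov P_{n-3}g_{n,w_-}$ to $\partial_{n+1}a_{n+1}$ and $\partial_{n+1}b_{n+1}$, respectively. We fix $m_{w_\pm}$ so that, after substitution of \eqref{out}, the two coefficients have modulus one. In the equation for $P_n$, the relations (a) give exactly the two quadratic terms in \eqref{red}, and the other relations give $O(\theta)$.

All these choices are independent of $\theta$. Let $C_1$ be a bound for $\|g^*_{n,w}\|_n$ over all admissible families.

\begin{lemma}\label{slave}
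One can fix $\theta$ so that the following holds. Let \eqref{amp} hold on $[0,T]$, with $(a_n,b_n,P_n)$ admissible, $\|g_{n,w}\|_n\le C_1+1$ and $\|\E_q\|_n\le\theta^{\ell_*+1}$. If $\|g_{n,w}-g^*_{n,w}\|_n\le\theta$ at $t=0$, then \eqref{red} holds and $\|g_{n,w}\|_n\le C_1+\frac12$ on $[0,T]$.
\end{lemma}

\begin{proof}
By the preceding discussion, $\partial_na_n$, $\partial_nb_n$ and $\partial_nP_n$ are bounded independently of $n$ and $\theta$. Hence so is $\partial_ng^*_{n,w}$. Suppose that $g-g^*=O(\theta)$ at the parents of $w$. Since $d_w\ge c/\theta$, \eqref{net} gives
$$(d_w^{-1}\partial_n+1)(g_{n,w}-g^*_{n,w})=O(\theta).$$
Thus $g_{n,w}-g^*_{n,w}=O(\theta)$ for all $w$, by induction on the level. By \eqref{out}, we obtain \eqref{red} with errors $O(\theta)$.
\end{proof}

\medskip\noindent{\bf The operator $A$.} For a node $q$ of generation $n$, put
$$D_q=\{k\in\R^3:|k-q|\le\delta r_q\rho^n\},\qquad e_q(k)=\mathcal P_ke_q/|\mathcal P_ke_q|.$$
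The nodes form finitely many orbits under $\Lambda$. So, for small $\delta$, the doubles of these balls are disjoint and avoid $0$, and $e_q(k)=e_q+O(\delta)$ on them. Let $K$ be large. Fix a smooth radial cutoff with values in $[0,1]$, equal to $1$ on the unit ball and supported in the ball of radius $1+1/K$. Let $\chi_q$ be its copy adapted to $D_q$. Define
$$A(k)=K|k|^2I-\sum_q\chi_q(k)\big(K|k|^2-\rho^{2n}d_q\big)\,e_q(k)e_q(k)^*.$$
Then $c_0|k|^2\le A(k)\le K|k|^2$, with $c_0>0$ independent of $K$. The symmetries in Proposition \ref{det}(a) hold by construction.

For $v\in V$, define scalar functions $v_q$ and $U_q$ by
$$\hat v_q=1_{D_q}\,\hat v\cdot\ov{e_q(k)},\qquad v_q(\xi)=U_q(\delta\xi)e^{\ii q\cdot\xi}.$$
Let $v^\flat$ have Fourier transform $\sum_q\hat v_q\,e_q(k)$, and put $v^\sharp=v-v^\flat$. This splitting commutes with $A$, and $\sup_q\rho^{-n}\|U_q\|_n$ is comparable to $\delta^{3/2}\|v^\flat\|_*$. Let $u_*$ be the field with $u_*^\sharp=0$ whose amplitudes are given by \eqref{init} and $g=g^*$. Only finitely many of them are nonzero, so Proposition \ref{det}(b) holds.

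Let $v$ be as in Proposition \ref{det}(c). Suppose that, on an interval $[0,T']\subset[0,T]$ and for all $n,w$,
\begin{equation}\label{boot}
\|a_n\|_n,\|b_n\|_n,\|P_n\|_n\le4,\qquad\|g_{n,w}\|_n\le C_1+1,\qquad\|v^\sharp\|_*\le1.
\end{equation}
Then $\|v\|_*\le C_\delta$. We shall improve these bounds. Below, $C$ is independent of $\delta,K,\eta$, and $C_\delta$ is independent of $K,\eta$.

Outside the thin shells ${\rm supp}\,\chi_q\setminus D_q$, the symbol $A$ acts on $v^\sharp$ as $K|k|^2$. In each dyadic annulus, these shells have relative measure at most $C/K$. Duhamel's formula and \eqref{bil} give
\begin{equation}\label{sharp}
\|v^\sharp\|_*\le\eta+C_\delta K^{-1/6}.
\end{equation}
By \eqref{bil} again,
\begin{equation}\label{err}
|\D_j(\zeta N(v+Z)-N(v^\flat))|_2\le C_\delta(\eta+K^{-1/6})\,2^{3j/2}.
\end{equation}

We now compute the contribution of $N(v^\flat)$ to $\partial_tU_q$. A pair $q',q''$ contributes only if $D_q$ meets $D_{q'}+D_{q''}$. The two largest of the three generations then differ by at most $C$.

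If $q=q'+q''$, all three generations are comparable, by Lemma \ref{ar}. The bilinear symbol differs from $c(q;q',q'')$ by $O(\delta\rho^n)$. By Young's inequality in frequency, we obtain the corresponding term of \eqref{amp}, up to $O(\delta\rho^{3n})$ in $\|\cdot\|_n$.

If $q\ne q'+q''$, let $n_-$ and $n_+$ be the least and the greatest of the three generations. Then $q-q'-q''$ is a nonzero element of $\Lambda^{n_--3}\LL$, so $\rho^{n_-}\le C\delta\rho^{n_+}$. There are two cases.
\begin{itemize}
\item One of $q',q''$ has generation $n_-$. The $L^1$ norm of the Fourier transform of its amplitude is $O(\rho^{n_-})$. The contribution is $O(\rho^{2n+n_-})$ in $\|\cdot\|_n$.
\item We have $n=n_-$. By the Cauchy--Schwarz inequality in frequency, the contribution is at most $C\rho^{4n}|U_{q'}|_2|U_{q''}|_2=O(\rho^{4n-n_+})$.
\end{itemize}
Both geometric series sum to $O(\delta\rho^{3n})$. Together with \eqref{err}, this proves \eqref{amp} with
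$$\|\E_q\|_n\le C\delta+C_\delta(\eta+K^{-1/6}).$$

We fix $\delta$, then $K$, then $\eta$, so that this bound is at most $\theta^{\ell_*+1}$ and the right side of \eqref{sharp} is at most $\frac12$. We also take $\eta$ so small that the initial conditions of Lemmas \ref{casc} and \ref{slave} hold. Since $v\in C([0,T];V)$, we have $\sup_t\|b_n\|_n=O(\rho^{-n/2})$ as $n\to+\infty$. The two lemmas and \eqref{sharp} now give $T'\le5\rho^{-2}$, and replace the bounds in \eqref{boot} by $3$, $C_1+\frac12$ and $\frac12$.

The suprema over $n$ of the quantities in \eqref{boot} are seminorms dominated by $\|v\|_*$, so they are continuous in time. The bounds are strict at $t=0$. Hence \eqref{boot} holds on all of $[0,T]$, and (c) follows.

Finally, multiply $A$ and $u_*$ by the same large constant and rescale time accordingly. This gives $A\ge2|k|^2$ and completes the proof of Proposition \ref{det}. \hfill$\square$

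\section{Small initial data}

We return to the question of \cite{BR}. The analogue of the small data theorem of that paper holds for our noise, but its anticipating hypothesis cannot be replaced by any condition known at time zero.

\begin{theorem}\label{small}
Let the $h_i$ be as in Theorem \ref{main}, and let $x$ be an $\mathcal F_0$-measurable random variable with values in $V$. There is an absolute constant $c>0$ such that $\tau=\infty$ on the event $\{\sup_t\zeta(t)\,\|x\|_{\dot H^{1/2}}\le c\}$. If $\lambda\ne0$, then
$$0<\PP(\tau<\infty\,|\,\mathcal F_0)\le c^{-1}\|x\|_{\dot H^{1/2}}\qquad\mbox{a.s. on }\{x\ne0\}.$$
In particular, for $\lambda\ne0$, equation \eqref{ns} has an adapted solution with paths in $C([0,\infty);V)$ if and only if $x=0$ almost surely.
\end{theorem}

\begin{proof}
Since $\G_0$ is unitary on every $\dot H^s$, the classical estimates apply to \eqref{rnd}:
$$\frac12\frac d{dt}\|y\|_{\dot H^s}^2+\|y\|_{\dot H^{s+1}}^2\le C\zeta\,\|y\|_{\dot H^{1/2}}\|y\|_{\dot H^{s+1}}^2,\qquad s=\tfrac12,\ 1.$$
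With $c=1/(2C)$, both norms are nonincreasing on the stated event, so $\tau=\infty$ there. The upper bound follows from the maximal inequality for the positive martingale $\zeta$. The lower bound is Theorem \ref{main}(i), because the noise is independent of $\mathcal F_0$.
\end{proof}

\begin{remark}\rm
For $\lambda=0$, our noise has the same differential order and the same pathwise energy identity as the transport noise of \cite{Ag}, which suppresses blow-up. It does not even change the modulus of the Fourier transform. These properties therefore do not suffice for regularization by noise.
\end{remark}

\begin{remark}\rm
Our noise lies outside the class treated in \cite{BR}. It has infinitely many matrix valued kernels, its total order is one, and the constant in \eqref{hyp} is large. The proof needs the noise to compete with the viscosity at all small scales. We do not know whether Theorem \ref{main}(i) can hold with finitely many kernels in $L^1$.
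\end{remark}

\end{document}
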